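# The threshold and the Brunet–Derrida front speed of a dilute Brownian SIR epidemic

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the SIR epidemic of Grimmett and Li on a Poisson cloud of Brownian particles in $\mathbb R^d$, $d\ge2$, in which all particles move. At low density we determine the threshold, the survival probability and the shape of the epidemic. The threshold removal rate is asymptotic to the Smoluchowski collision rate $\beta$, and at removal rate $\alpha<\beta$ the survival probability is asymptotic to $1-\alpha/\beta$. The infected region is a ball growing at the Fisher–KPP speed multiplied by $1-\pi^2/(2\log^2N)$, up to a relative error $o(\log^{-2}N)$. Here $N$ is the number of particles per diffusion volume. The proof uses neither monotonicity nor subadditivity.

## 1. Introduction

Let $d\ge2$. Particles start from a Poisson process of intensity $\lambda$ in $\mathbb R^d$, with one extra particle at the origin, and move as independent standard Brownian motions. The extra particle is infectious and the others are susceptible. A susceptible particle becomes infectious as soon as it is within distance 1 of an infectious one. Infectious particles are permanently removed at rate $\alpha\ge0$. This is the *Brownian diffusion model* of Grimmett and Li [GL].

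The epidemic *survives* if infinitely many particles are infected, and $\theta(\lambda,\alpha)$ denotes the probability of this event. Let $\mathcal K_t$ be the set of points that have been within contact distance of an infectious particle by time $t$.

Grimmett and Li ask whether the epidemic survives for small $\alpha$, whether there is a critical value of $\alpha$, and whether there is a shape theorem (their Problems B, C and E). The obstacle is the lack of monotonicity: a particle that is infected earlier is also removed earlier.

### 1.1 Results

Let $\sigma_d$ be the area of the unit sphere in $\mathbb R^d$, and put

$$
\beta=\begin{cases}4\pi\lambda/\log(1/\lambda),&d=2,\\ (d-2)\sigma_d\lambda,&d\ge3,\end{cases}
\qquad N=\lambda\beta^{-d/2}.
$$

Then $N\to\infty$ as $\lambda\to0$.

**Theorem 1 (threshold).** *Let $d\ge2$ and $\delta\in(0,1)$. There is $\lambda_0>0$ such that, for all $\lambda<\lambda_0$ and $\alpha\ge0$,*

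$$|\theta(\lambda,\alpha)-(1-\alpha/\beta)_+|\le\delta .$$

*Moreover $\theta>0$ if $\alpha\le(1-\delta)\beta$, and $\theta=0$ if $\alpha\ge(1+\delta)\beta$.*

**Theorem 2 (shape and speed).** *Let $d\ge2$ and $\delta\in(0,1)$. There is $\lambda_0>0$ such that the following holds for all $\lambda<\lambda_0$ and $0\le\alpha\le(1-\delta)\beta$. Put*

$$v_\pm=\sqrt{2(\beta-\alpha)}\left(1-\frac{\pi^2\mp\delta}{2\log^2N}\right).$$

*(a) Almost surely, $\mathcal K_t\subset B(0,v_+t)$ for all large $t$.*

*(b) Conditionally on survival, with probability at least $1-\delta$,*

$$\sup_{|w|\le v_-t}\operatorname{dist}(w,\mathcal K_t)=o(t)\qquad(t\to\infty).$$

In three dimensions, for example, the threshold is $(4\pi+o(1))\lambda$ and the speed is

$$\sqrt{8\pi\lambda-2\alpha}\,\left(1-\frac{2\pi^2+o(1)}{\log^2\lambda}\right).$$

Time tends to infinity first, at fixed $\lambda$, so these statements are not consequences of a finite-time scaling limit.

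Theorem 2 also describes the positions of the infected or removed particles, which is the set in Problem E. Indeed, by Borel–Cantelli, for large $t$ no particle that visits $B(0,Ct)$ by time $t$ moves more than $t^{2/3}$ during $[0,t]$. The two sets are therefore at Hausdorff distance $o(t)$.

### 1.2 Previous work and what is new

Grimmett and Li proved extinction when the mean number of particles contacted by one infective is less than 1. The assertion $\theta=0$ in Theorem 1 is the low-density form of their result. Hartarsky and Lichev [HL] proved extinction for $d=1$, and a linear upper bound on the spread.

Dauvergne and Sly [DS] proved survival, linear growth and herd immunity for the lattice model at sufficiently small removal rate. Sepehri and Afshar [SA1] proved the corresponding results for the Brownian model, which settles Problem B. These are the best previous results on survival. They do not locate the threshold, and their inner and outer speeds are unrelated constants.

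Without removal, Kesten and Sidoravicius [KS] proved a shape theorem on the lattice, with an unidentified speed. For the monotone frog model, Fukushima and Kubota [FK] recently found the order of magnitude of the speed at low density.

Brunet and Derrida [BD] predicted the $\log^{-2}N$ correction to the speed of such fronts. It was proved for branching-selection systems on the line by Bérard and Gouéré [BG], and for the one-dimensional noisy FKPP equation by Mueller, Mytnik and Quastel [MMQ]. In higher dimensions, Berestycki and Zhao [BZ] treat $N$ particles under a global selection rule. Maillard and Penington [MP] obtain the first-order shape for a branching random walk with weak competition.

The new results here are survival up to the asymptotically exact threshold, the survival probability, and the speed to second order. To my knowledge, even the first-order term of the speed is new, including for $\alpha=0$. I also know of no earlier proof of the Brunet–Derrida correction for a locally interacting system in dimension at least two.

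The theorems answer Problems C and E asymptotically as $\lambda\to0$. They do not give an exact critical value or an exact limiting speed at fixed $\lambda$, and Theorem 2(b) leaves out a small part of the survival event.

### 1.3 Method

A chain of infections that outruns $v_+$ must make many climbs of height about $\log N$ in a moving frame. Such climbs are rare even when every particle of the cloud is allowed to start one. This adapts an idea of [BG].

For the lower bound, we minimise the sum of the infection time and a Lipschitz test function, as in the theory of viscosity solutions. The minimiser has an infection-free backward space-time cone, so the susceptible particles near it have not been depleted. We show that the infection advances from such a point at the required speed, except near sparse defects. A test function that has a hill over a defect then pushes the minimiser off it.

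This deterministic argument (Lemma 6.1) replaces the competing-growth comparison of [SS, DS], and it loses almost nothing in speed. The conditional Poisson description of the susceptible particles and its likelihood ratio are known; see [DS, SA2]. Our weight function is a variant of the usual $e^{-vs}\sin\kappa s$ of [BD, BBS].

## 2. Preliminaries

### 2.1 Conventions

Multiply lengths by $\sqrt\beta$ and times by $\beta$. The density becomes $N$, the contact radius $r=\sqrt\beta$, and the removal rate $a=\alpha/\beta$. Put

$$\Lambda=\log N,\qquad h=\Lambda^{-8}.$$

Note that $r$ is smaller than every power of $1/\Lambda$. *Step $n$* is the interval $[nh,(n+1)h]$. Let $I_n(B)$ be the number of infectious particles in $B$ at time $nh$, and let $I_n=I_n(\mathbb R^d)$. Balls are closed unless stated otherwise.

Fix $\varepsilon\in(0,1/10)$. Constants $c,C$ and asymptotic notation depend only on $d$ and $\varepsilon$, and $\lambda$ is always small enough in terms of these. From Section 3.2 onwards we assume $a\le1-\varepsilon$ and write $c_*=\sqrt{2(1-a)}$.

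A particle $\omega$ consists of a path $\omega(\cdot)$ and an independent rate-$a$ Poisson process of *marks*. It is infectious on the closed interval from its infection to its next mark. The non-initial particles form a Poisson process $\Pi$ whose intensity $\nu$ is stationary and reversible in time. Every infection descends from the initial particle through finitely many transmissions. We ignore null events, such as a mark falling exactly at a grid time or an infection time.

We use the multivariate Mecke formula [LP, Theorem 4.4]. It says that the expected sum of a nonnegative function over $k$-tuples of distinct points of $\Pi$ equals its expected $\nu^{\otimes k}$-integral, with the tuple added to $\Pi$.

### 2.2 The Wiener sausage

For a path $g$, let $W_t(g)$ be the volume of $\bigcup_{s\le t}B(g(s),r)$. Write $W=W_h$ and $\|g\|=\sup_{s\le h}|g(s)-g(0)|$.

The mean volume of the radius-1 sausage of standard Brownian motion up to time $t\to\infty$ is known [Sp, Ge]. It equals $\frac12(d-2)\sigma_dt+O(\sqrt t)$ for $d\ge3$, and $2\pi t/\log t+O(t/\log^2t)$ for $d=2$.

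For independent standard Brownian motions $b,b'$, the variable $W_t(b-b')$ is distributed as $r^d$ times the radius-1 volume at time $2t/r^2$. Since $Nr^d=\lambda$, our choice of $\beta$ gives

$$N\,\mathbb EW_t(b-b')=t\,(1+O(\Lambda^{-3})),\qquad h/2\le t\le h. \tag{2.1}$$

Ordering the times at which $k$ given points are covered, and applying the strong Markov property, gives

$$\mathbb E\,W(b-b')^k\le k!\,\big(\mathbb EW(b-b')\big)^k. \tag{2.2}$$

### 2.3 Links and chains

A *link* of length $m\ge0$ in a step is a sequence of distinct particles $j_0,\dots,j_m$, with $j_1,\dots,j_m\in\Pi$, in which consecutive particles come within distance $r$ during the step. It is *open* unless $m=0$ and $j_0$ has a mark in the step. Its *displacement* is the final position of $j_m$ minus the initial position of $j_0$.

Let $b_l$ be the increment of $j_l$ in the step. The *span* of the link is $D=\sum_l(2\|b_l\|+r)$. All its particles stay within distance $D$ of the initial position of $j_0$.

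By the Mecke formula, the expected sum of $e^{D/\sqrt h}$ over links of length $m$ from a given particle is

$$N^m\,\mathbb E\Big[e^{D/\sqrt h}\prod_{l=1}^mW(b_{l-1}-b_l)\Big]\le C(Ch)^m. \tag{2.3}$$

For the inequality, apply Hölder to three groups: the exponential, the odd factors and the even factors. Each group is a product of independent variables, and (2.1)–(2.2) apply.

Let $M$ be the mean measure of the displacements of open links from a given particle. By (2.1) and (2.3),

$$M=e^{-ah}\mathcal N(0,h\,\mathrm{Id})+M',\qquad M'(\mathbb R^d)=h(1+O(\Lambda^{-3})),\qquad \int e^{|y|/\sqrt h}M'(dy)\le Ch. \tag{2.4}$$

In particular $\int e^{|y|}M(dy)\le2$.

A *chain* is a sequence of open links in consecutive steps, each starting with the last particle of the previous one, with no other repetition of particles. By the Mecke formula and independence of increments, the displacement sequences of $n$-step chains from a given particle have mean measure $M^{\otimes n}$.

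Following its ancestry shows that every particle infectious at time $nh>0$ ends an $n$-step chain from the initial particle. The same count with the marks ignored shows that only finitely many particles can be reached in finite time. So the epidemic is well defined.

Let $U_t$ be the union of the radius-$r$ balls about the particles infectious at time $t$. Then $\mathcal K_t=\bigcup_{s\le t}U_s$ is compact and connected, and contains $0$. Put

$$\tau(y)=\inf\{t:y\in\mathcal K_t\},\qquad \tau(B)=\inf_{y\in B}\tau(y).$$

Thus $\{\tau\le t\}=\mathcal K_t$.

### 2.4 The susceptible particles given the history

Let $\mathcal F_n$ be generated by the paths and marks, up to time $nh$, of the particles infected by time $nh$. Define

$$H_n=\{\omega:\omega(t)\in U_t\text{ for some }t\le nh\},\qquad
\mathfrak m_n(B)=\nu\{\omega\in H_n\setminus H_{n-1}:\omega(nh)\in B\}.$$

Here $H_{-1}=\varnothing$ and $\mathcal F_{-1}$ is trivial. The *depletion* $q_n(z)$ is the probability that a Brownian path run backwards from $z$ at time $nh$ belongs to $H_n$. By reversibility,

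$$N\int_Bq_n=\nu\{\omega\in H_n:\omega(nh)\in B\}. \tag{2.5}$$

**Lemma 2.1.** *(i) Given $\mathcal F_n$, the susceptible particles at time $nh$ form a Poisson process of intensity $N(1-q_n(z))\,dz$. The future increments and marks of the susceptible and infectious particles are independent and have their original laws.*

*(ii) If $a\le1$, $n\ge0$, and the set $B$ is $\mathcal F_{n-1}$-measurable, then*

$$\mathbb E\big[\exp\big(\tfrac12\mathfrak m_n(B)-I_n(B)\big)\,\big|\,\mathcal F_{n-1}\big]\le1 .$$

*Proof.* Condition on the initial particle. Call a finite set $\mathcal A$ of particles *consistent* if all of $\mathcal A$ is infected by time $nh$ in the epidemic run on $\mathcal A$ and the initial particle alone. Let $H(\mathcal A)$ be the set $H_n$ of that epidemic.

A set $\mathcal A\subset\Pi$ is the set of points infected by time $nh$ exactly when it is consistent and $\Pi\setminus\mathcal A$ misses $H(\mathcal A)$. By the Mecke formula, the infected set therefore has law

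$$\sum_{k\ge0}\frac1{k!}\,1\{\mathcal A\text{ consistent}\}\,e^{-\nu(H(\mathcal A))}\,\nu^{\otimes k}(d\mathcal A). \tag{2.6}$$

Given this set, the other points are Poisson with intensity $\nu$ restricted to $H(\mathcal A)^c$. Consistency and $H(\mathcal A)$ involve only times up to $nh$. This proves (i).

For (ii), condition on $\mathcal F_{n-1}$ and on the future of the particles then infectious (on the initial particle if $n=0$). The newly infected set has a law of the form (2.6), with the susceptible intensity $\nu'$ in place of $\nu$.

Let $\phi(\omega)$ indicate that $\omega(nh)\in B$ and that $\omega$ has no mark in step $n-1$. Multiplying (2.6) by

$$\exp\Big(-\sum_{\omega\in\mathcal A}\phi(\omega)+\int_{H(\mathcal A)}(1-e^{-\phi})\,d\nu'\Big)$$

gives the same formula for the intensity $e^{-\phi}\nu'$, whose total mass is at most 1. The sum is at most $I_n(B)$. The integral is at least $(1-e^{-1})e^{-ah}\mathfrak m_n(B)\ge\mathfrak m_n(B)/2$. ∎

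### 2.5 A weight function

Let $v\in[c,\sqrt2]$ and $\kappa\in(0,1)$. Define a continuous function $p$ as follows. It vanishes on $(-\infty,0]$. It then solves $p'=(p-v)^2+\kappa^2$ until it reaches 4, at a point $R$. It equals 4 on $[R,\infty)$.

Put $F(s)=\exp(-\int_0^sp)$. Then $F$ is nonincreasing and $C^{1,1}$, it equals 1 on $(-\infty,0]$, and

$$|(\log F)'|\le4,\qquad
\tfrac12F''+vF'=\begin{cases}-\frac12(v^2+\kappa^2)F&\text{on }(0,R),\\ (8-4v)F&\text{on }(R,\infty).\end{cases} \tag{2.7}$$

Also $|F'''|\le CF$ on $(0,R)$. Changing variables from $s$ to $p$ gives

$$R=\int_0^4\frac{dp}{(p-v)^2+\kappa^2}=\frac\pi\kappa+O(1),\qquad
\int_0^R(p-v)\,ds=\frac12\log\frac{(4-v)^2+\kappa^2}{v^2+\kappa^2}=O(1).$$

Hence

$$F(R)\asymp e^{-\pi v/\kappa}. \tag{2.8}$$

## 3. Upper bounds

### 3.1 Extinction

**Proposition 3.1.** *If $a\ge1+\varepsilon$ then $\theta=0$. For every $a$, we have $\theta\le(1-a)_++2\varepsilon$.*

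*Proof.* If $a\ge1+\varepsilon$, then $M(\mathbb R^d)<1$ by (2.4), so $\mathbb EI_n\le M(\mathbb R^d)^n\to0$.

For the second claim we may assume $2\varepsilon<a<1+\varepsilon$. Put $z=\min(a,1)-\varepsilon$, and condition on $\mathcal F_n$ with $I_n=k\le\Lambda$.

Let $Z$ count the links of positive length in step $n$ that lead from an infectious particle through susceptible ones. By Lemma 2.1(i), $Z$ has mean at most $kM'(\mathbb R^d)$ and is independent of the marks of the $k$ infectious particles. Now $I_{n+1}$ is at most $Z$ plus the number of those particles that are unmarked in the step. Since $z^Z\ge1-(1-z)Z$,

$$\mathbb E[z^{I_{n+1}}\mid\mathcal F_n]\ge\big(z+(1-z)(1-e^{-ah})\big)^k\big(1-(1-z)kM'(\mathbb R^d)\big).$$

The right side equals $z^k\big(1+kh(1-z)(a/z-1+O(\Lambda^{-3}))\big)$, which is at least $z^k$.

While $I_n\in[1,\Lambda]$, extinction in the next step has conditional probability bounded below, so $I_n$ eventually leaves this interval. Also $\mathbb P(I_0>1)\le C\lambda$. By optional stopping, the extinction probability is at least $z-z^\Lambda-C\lambda$. ∎

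### 3.2 The speed

In this subsection only, let

$$\kappa=\frac{\pi c_*}{(1+2\varepsilon)\Lambda},\qquad v^2=c_*^2-(1-\varepsilon)\kappa^2 .$$

By (2.8), $F(R)\asymp N^{-1-2\varepsilon}$.

**Proposition 3.2.** *Almost surely, $\limsup_{t\to\infty}t^{-1}\sup_{y\in\mathcal K_t}|y|\le v+3\Lambda^{-3}$.*

*Proof.* By taking a countable dense set of directions, it suffices to bound $y\cdot e$ for a fixed unit vector $e$. For a chain with displacements $y_1,y_2,\dots$, put $Y_l=\sum_{i\le l}(y_i\cdot e-vh)$. A chain is a *climb* if $Y_l\in[0,R-2)$ before its last step and $Y_l\ge R-2$ after its last step.

*Step 1: climbs are rare.* For $s\in[1,R-1]$, Taylor's formula together with (2.4) and (2.7) gives

$$\int F(s+vh-y\cdot e)\,M(dy)=F(s)\Big(1+h\big(1-a-\tfrac12(v^2+\kappa^2)+O(\Lambda^{-3})\big)\Big)\le F(s).$$

The inequality holds because $1-a-\frac12(v^2+\kappa^2)=-\varepsilon\kappa^2/2$. Iterate it with $s=R-1-Y_l$. The expected number of climbs, of all durations, from a given particle at a given grid time is then at most

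$$F(R-1)/F(1)\le CN^{-1-2\varepsilon}. \tag{3.1}$$

*Step 2: regularity of chains.* Almost surely, for all large $n$, every $n$-step chain from the initial particle has the following three properties:

- $\sum_i|y_i|\le n$;
- $\sum_i|y_i|1\{|y_i|>1\}\le nh\Lambda^{-3}$;
- every link, open or not, that extends it by a further step without repeating a particle has span at most $nh\Lambda^{-3}$.

Indeed, (2.4) gives $\int\exp\big(|y|1\{|y|>1\}/(2\sqrt h)\big)M(dy)\le e^{2h}$. By Markov's inequality and (2.3), the expected numbers of violations are at most $(2/e)^n$, $e^{2nh-nh\Lambda/2}$ and $Ce^{2nh-nh\Lambda}$ respectively. All three are summable.

*Step 3: a fast chain contains many climbs.* Suppose such a chain has $Y_n\ge2nh\Lambda^{-3}$. Put $n_0=0$, and let $n_j$ be the first $m>n_{j-1}$ with

$$Y_m-\min_{n_{j-1}\le l\le m}Y_l\ge R-2 .$$

The part of the chain from this minimum to $n_j$ is a climb, and $Y_{n_j}-Y_{n_{j-1}}\le R-2+|y_{n_j}|$. If $J'$ climbs are completed by step $n$, it follows that $Y_n\le(J'+1)R+nh\Lambda^{-3}$. Since $R\le C\Lambda$, for large $n$ there are at least $J=\lceil n\Lambda^{-13}\rceil$ climbs.

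*Step 4: counting.* Record the starting times of the first $J$ climbs and the unit lattice cubes in which they start. Because $\sum|y_i|\le n$, there are at most $(Cn/J)^{(d+1)J}\le\Lambda^{CJ}$ possible records.

The climbs occupy disjoint time intervals. They use distinct particles, except that a climb may start with the last particle of the preceding climb (or with the initial particle, for the first climb).

Fix a record, apply the Mecke formula to the climbs alone, and integrate them out from last to first. A new starting particle in the prescribed cube contributes a factor $N$, and a reused one contributes at most 1. In both cases its later increments and marks are independent of the earlier climbs, so (3.1) applies.

The probability that a regular chain has $Y_n\ge2nh\Lambda^{-3}$ is therefore at most

$$\big(\Lambda^C(N+1)N^{-1-2\varepsilon}\big)^J,$$

which is summable in $n$. The third property in Step 2 controls the infection between grid times, and the proposition follows. ∎

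## 4. One step of growth

For the rest of the paper let

$$\kappa=\frac{\pi c_*}{(1-2\varepsilon)\Lambda},\qquad v^2=c_*^2-(1+\varepsilon)\kappa^2,\qquad \gamma=\frac{\varepsilon\kappa^2}4\asymp\Lambda^{-2}.$$

Then $1-a-\frac12(v^2+\kappa^2)=2\gamma$ and $F(R)\asymp N^{-1+2\varepsilon}$. We also fix

$$A=\sqrt\Lambda,\qquad \vartheta=\Lambda^{-11},\qquad K=\Lambda^{23},\qquad G=\Lambda^{24},\qquad L=\Lambda^{30}.$$

A point $x$ is *clean* at time $nh$ if $\int_{B(x,1)}q_n\le\Lambda^{-10d}$.

The next lemma holds whatever the other infectious particles do. The reason is that the model is monotone within a single step. A susceptible particle that is contacted during a step, and has no mark in that step, is infectious at its end regardless of who infected it first.

**Lemma 4.1.** *Condition on $\mathcal F_n$. Let $1,\dots,k$, with $k\le N^{1-\varepsilon}$, be infectious particles at clean points $x_1,\dots,x_k$. There are indicators $\chi_1,\dots,\chi_k$ with the following properties.*

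*(i) They are determined by the motion and marks in step $n$ of these $k$ particles and of the susceptible particles that start the step in $\bigcup_jB(x_j,1)$.*

*(ii) If $\chi_j=1$, then $j$ has no mark in the step and has a* child*: a particle that is susceptible at time $nh$, and is infectious and in $B(x_j,4\Lambda^{-3})$ at time $(n+1)h$. Different particles have different children.*

*(iii) Let $\mathcal G_j$ be generated by the motion, marks and indicators of $1,\dots,j$. The motion and marks of $j$ are independent of $\mathcal G_{j-1}$, and*

$$\mathbb P(\chi_j=1\mid\mathcal G_{j-1})\ge h(1-C\Lambda^{-3}).$$

*Proof.* Shift the step to $[0,h]$. Particle $j$ follows $x_j+b_j$, and the susceptible intensity is $\nu'(d\omega)=(1-q_n(\omega(0)))\nu(d\omega)$.

Let $t_0=\Lambda^{-11}$. For a fixed path $g$, put $\Gamma(g)=t_0^{-d/2}\,\mathbb EW(b'-g)$, where $b'$ is a Brownian motion. The density of $b'(t_0)$ is at most $t_0^{-d/2}$, so for every $x$,

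$$\mathbb P\big(x+b'\text{ comes within }r\text{ of }g\text{ during }[t_0,h]\big)\le\Gamma(g). \tag{4.1}$$

Let $E_j^\circ$ be the set of $\omega$ that come within $r$ of particle $j$ during $[t_0,h]$. By (2.1), (2.2) and Cauchy–Schwarz, with $b$ a further independent Brownian motion,

$$\mathbb E\int_{E_j^\circ}\Gamma\,d\nu\le t_0^{-d/2}N\,\mathbb E\big[W(b_j-b)W(b'-b)\big]\le\Lambda^C/N .$$

Call $j$ *regular* if it has no mark in the step, $\|b_j\|\le\Lambda^{-3}$, and $\int_{E_j^\circ}\Gamma\,d\nu\le N^{-1+\varepsilon/2}$. The last two conditions fail with probability at most $N^{-\varepsilon/3}$.

If $j$ is regular, let $E_j$ consist of the $\omega\in E_j^\circ$ that have no mark in the step and satisfy $\|\omega\|\le\Lambda^{-3}$. Otherwise let $E_j=\varnothing$. Let $\chi_j$ indicate that some susceptible particle lies in $E_j\setminus\bigcup_{i<j}E_i$. This gives (i), (ii) and the independence in (iii).

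Put $\mu_j=\nu'(E_j\setminus\bigcup_{i<j}E_i)$. We estimate its conditional mean in three parts.

- By (2.1) at time $h-t_0$, together with (2.2) and Cauchy–Schwarz for the discarded paths, $\mathbb E\nu(E_j)\ge h(1-C\Lambda^{-3})$.
- By (4.1) and cleanness, the loss from depletion is
$$\mathbb E(\nu-\nu')(E_j)\le N\,\mathbb E\Gamma(b_j)\int_{B(x_j,1)}q_n\le h\Lambda^{-3}.$$
- By (4.1) and regularity, the loss from overlaps is
$$\sum_{i<j}\mathbb E[\nu(E_i\cap E_j)\mid\mathcal G_{j-1}]\le\sum_{i<j}\int_{E_i}\Gamma\,d\nu\le N^{-\varepsilon/2}.$$

So $\mathbb E[\mu_j\mid\mathcal G_{j-1}]\ge h(1-C\Lambda^{-3})$. Also $\mathbb E[\mu_j^2\mid\mathcal G_{j-1}]\le Ch^2$ by (2.2). Since $\mathbb P(\chi_j=1\mid\mathcal G_{j-1})=\mathbb E[1-e^{-\mu_j}\mid\mathcal G_{j-1}]$, (iii) follows. ∎

We first use this to start the epidemic.

**Lemma 4.2.** *The event $\Omega_0=\big\{\sum_{n\le2K}I_n(B(0,G))\ge2K\big\}$ has probability at least $1-a-o(1)$.*

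*Proof.* Let $T$ be the first $n$ at which one of the following occurs:

$$I_n=0,\qquad \sum_{m\le n}I_m\ge2K,\qquad \sum_{m\le n}\big(\tfrac12\mathfrak m_m(\mathbb R^d)-I_m\big)\ge\Lambda .$$

Then $T\le2K$. By Lemma 2.1(ii), the third alternative ever occurs with probability at most $1/N$. For $n<T$, (2.5) gives $\int q_n\le(4K+2\Lambda)/N$, so every point is clean.

Put $z=a+\Lambda^{-2}$, and apply Lemma 4.1 to all the infectious particles. We get

$$\mathbb E\big[z^{1\{j\text{ unmarked}\}+\chi_j}\,\big|\,\mathcal G_{j-1}\big]\le z+(1-z)ah-z(1-z)h(1-C\Lambda^{-3})\le z .$$

Hence $z^{I_{n\wedge T}}$ is a supermartingale, and $\mathbb P(I_T=0)\le z$.

Finally, by counting chains, the probability that an infectious particle lies outside $B(0,G)$ at some time $nh$ with $n\le2K$ is at most $C\lambda+\sum_{n\le2K}2^ne^{-G}=o(1)$. ∎

Now truncate the weight function by setting $f=(F-F(R+2A))_+$. For a centre $w$ and a real number $\rho$, define

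$$S_n^w(\rho)=\int f(|x-w|-\rho)\,I_n(dx).$$

This is continuous and nondecreasing in $\rho$, and it vanishes for $\rho\le-R-2A$. We have $f\ge\frac12$ on $(-\infty,0]$ and $f(R+A+1)\ge ce^{-4A}N^{-1+2\varepsilon}$. Therefore

$$S_n^w(\rho)\le K\quad\Longrightarrow\quad I_n\big(B(w,\rho+R+A+1)\big)\le N^{1-\varepsilon}. \tag{4.2}$$

**Lemma 4.3.** *Consider finitely many $\mathcal F_n$-measurable pairs $(w,\rho)$ for which the balls $B(w,\rho+R+2A)$ are disjoint. Suppose that each pair satisfies $\rho\ge\Lambda^3$ and $S^w_n(\rho)\le K$, and that all infectious particles in $B(w,\rho+R+1)$ are at clean points. Then*

$$\mathbb E\Big[\prod_{(w,\rho)}\exp\Big(\vartheta\big(1+\tfrac12\gamma h\big)S_n^w(\rho)-\vartheta S_{n+1}^w(\rho-vh)\Big)\,\Big|\,\mathcal F_n\Big]\le1 .$$

*Proof.* First take a single pair. List the infectious particles with $s_j:=|x_j-w|-\rho<R+2A$, beginning with those that have $s_j\le R+1$. By (4.2), Lemma 4.1 applies to this first group. For the others put $\chi_j=0$. Let $s_j(t)=|x_j+b_j(t)-w|-\rho+vt$, and define

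$$Z_j=1\{j\text{ unmarked}\}\,f(s_j(h))+\chi_j\,f(s_j+5\Lambda^{-3}).$$

Then $S^w_{n+1}(\rho-vh)\ge\sum_jZ_j$. We claim that

$$\mathbb E[Z_j\mid\mathcal G_{j-1}]\ge f(s_j)+\gamma hF(s_j). \tag{4.3}$$

By Itô's formula,

$$\frac d{dt}\mathbb EF(s_j(t))=\mathbb E\big[(\tfrac12F''+vF')(s_j(t))\big]+O(\Lambda^{-3})\,\mathbb EF(s_j(t)).$$

The error is the curvature term. It is small because $F'$ vanishes when the particle is within distance $\rho-vh$ of $w$.

Suppose $s_j\le R+1$. Since $\frac12F''+vF'\ge-\frac12(v^2+\kappa^2)F$ almost everywhere, the first term of $Z_j$ has mean at least

$$F(s_j)\Big(1-h\big(a+\tfrac12(v^2+\kappa^2)+C\Lambda^{-3}\big)\Big)-F(R+2A).$$

The second term has conditional mean at least $h(1-C\Lambda^{-3})F(s_j)$, because $F(R+2A)\le e^{-A}F(s_j)$. The sum is at least $f(s_j)+h(2\gamma-C\Lambda^{-3})F(s_j)$, which gives (4.3).

Suppose $s_j>R+1$. Then $s_j(t)>R$ unless $|b_j(t)|\ge1$, and this event contributes only $O(h)F(s_j)$ to the derivative above. By (2.7), the mean of $Z_j$ is at least

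$$f(s_j)+h(8-4v-a-C\Lambda^{-3})F(s_j).$$

As $8-4\sqrt2-1>1$, (4.3) holds in this case too.

By (2.7), $\mathbb E[Z_j^2\mid\mathcal G_{j-1}]\le CF(s_j)^2\le CF(s_j)$. Using $e^{-x}\le1-x+x^2/2$ for $x\ge0$, and $\vartheta=o(\gamma h)$, we obtain

$$\mathbb E[e^{-\vartheta Z_j}\mid\mathcal G_{j-1}]\le\exp\big(-\vartheta(1+\tfrac12\gamma h)f(s_j)\big).$$

Iterating over $j$ proves the lemma for one pair. For different pairs, the variables $Z_j$ depend on particles that start the step in disjoint balls. They are therefore conditionally independent by Lemma 2.1(i). ∎

## 5. The infection advances from leading points

Call $x\in\mathbb R^d$ **$\xi$-leading** if $\tau(x)<\infty$ and

$$\tau(y)\ge\tau(x)-\xi|y-x|\quad\text{for all }y\in\mathbb R^d.$$

Call it **$(L,\eta,u,\xi)$-stalled** if it is $\xi$-leading and some $w\in B(x,L)$ satisfies

$$\tau(B(w,\eta))>\tau(x)+uL .$$

In this section $\xi=8/v+1$ and $v_0=1/(2\xi)<v$.

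**Proposition 5.1.** *There is a random set $\mathcal D\subset\mathbb Z^d$ of* defects *with the following properties.*

*(i) $\mathbb P(\mathcal V\subset\mathcal D)\le N^{-|\mathcal V|/4}$ for every finite $\mathcal V\subset\mathbb Z^d$ whose points are at least $20L$ apart.*

*(ii) On $\Omega_0$, every $(L,\Lambda^{24},1/v+\Lambda^{-3},\xi)$-stalled point is within distance $2L$ of $\mathcal D$.*

### 5.1 Definition of the defects

For $w\in\mathbb Z^d$ and an integer $0\le j\le8\xi L/h$, we define a ball shrinking towards $w$, called the *run* $(w,j)$. It shrinks at speed $v_0$ for $j$ steps and then at speed $v$. It also retreats whenever it becomes crowded.

Let $n_0$ be the first $n$ with $nh\ge\tau(B(w,6L))$. If $n_0=\infty$, there is no run. Otherwise put $\rho^*=L+5G$ and $\rho'_{n_0}=\rho^*+v_0hj$. For $n\ge n_0$, let

$$\rho_n=\max\{\rho\le\rho_n':S_n^w(\rho)\le K\},\qquad
\rho'_{n+1}=\begin{cases}\rho_n-v_0h,&n<n_0+j,\\ \rho_n-vh,&n\ge n_0+j.\end{cases}$$

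The run *retreats* at $n$ if $\rho_n<\rho_n'$, and in that case $S_n^w(\rho_n)=K$. It ends at $n_2$, the first $n$ with $\rho_n<\Lambda^3$. The run is adapted to $(\mathcal F_n)$. It satisfies $n_2-n_0\le\Lambda^{39}$ and $\rho_n+R+2A\le6L$.

For $n_0\le n<n_2$, if all infectious particles in $B(w,\rho_n+R+1)$ are at clean points, put

$$X_n=\exp\Big(\vartheta\big(1+\tfrac12\gamma h\big)S_n^w(\rho_n)-\vartheta S^w_{n+1}(\rho'_{n+1})\Big).$$

Otherwise put $X_n=1$.

A site $w\in\mathbb Z^d$ is a defect if it is of one of the following three types.

- It is *unlucky* if $\prod_{n=m}^{n_2-1}X_n\ge N$ for some run $(w,j)$ and some $m\in[n_0,n_2)$.
- It is *overdrawn* if, for some $n$ and some integer $\varrho\in[1,6L]$,
$$\sum_{m\le n}\big(\tfrac12\mathfrak m_m(B(w,\varrho))-I_m(B(w,\varrho))\big)\ge\Lambda .$$
- It is *thin* if $|w|>2G$, $\tau(B(w,G))<\infty$, and
$$\sum_{n:\ nh<\tau(B(w,G))+h}I_n(B(w,3G))<2K .$$

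### 5.2 Proof of (i)

We show, for each type, that all sites of $\mathcal V$ are of that type with probability at most $(\Lambda^C/N)^{|\mathcal V|}$. This suffices. If $\mathcal V\subset\mathcal D$, then at least a third of its sites share a type, so

$$\mathbb P(\mathcal V\subset\mathcal D)\le3^{|\mathcal V|}(\Lambda^C/N)^{|\mathcal V|/3}\le N^{-|\mathcal V|/4}.$$

*Unlucky sites.* For each $w\in\mathcal V$, fix $j$ and $m-n_0$. There are at most $\Lambda^C$ choices per site. By Lemma 4.3, and since $\rho'_{n+1}\ge\rho_n-vh$, the running product of the selected factors $X_n$ over all the sites is a nonnegative supermartingale started at 1. It reaches $N^{|\mathcal V|}$ with probability at most $N^{-|\mathcal V|}$.

*Overdrawn sites.* Fix $\varrho$ for each site, and stop the sum for each site when it first reaches $\Lambda$. Apply Lemma 2.1(ii) to the union of the balls that have not yet been stopped. It shows that the exponential of the total is a supermartingale, and the same bound follows.

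*Thin sites.* Around each $w\in\mathcal V$, take the spheres of radii $G+5i$ for $0\le i\le G/5$. For each such sphere $\Sigma$, start a *trial* at time $\tau(\Sigma)$ by choosing an infectious particle within distance $r$ of $\Sigma$. The trial succeeds if, during the next $h$ units of time, this particle has no mark and moves by less than 1. It is decided as soon as either condition fails.

Work in the filtration generated by the paths and marks of all particles. Given the past at its start, a trial succeeds with a fixed probability $p_0\ge\frac12$. Let $P^\Sigma_t$ equal $p_0$ before the trial starts, and the conditional probability of success afterwards. This bounded martingale is a stochastic integral against the Brownian motion and compensated marks of the chosen particle, over the period in which the trial is undecided.

During that period the particle is within distance 2 of $\Sigma$. Hence no particle takes part in two undecided trials at once, and the martingales $P^\Sigma$ have pairwise zero covariation. By Itô's formula, $\prod_\Sigma(1-P_t^\Sigma/2)$ is a martingale. Its mean is at most $(3/4)^{|\mathcal V|G/5}$.

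Suppose $w$ is thin. Since $\mathcal K_t$ is connected and contains $0$, all the trials of $w$ start by time $\tau(B(w,G))$. Each success places an infectious particle within distance 2 of its own sphere at the next grid time. So fewer than $2K$ of these trials succeed.

If all sites of $\mathcal V$ are thin, the final value of the martingale is therefore at least $4^{-K|\mathcal V|}$. This has probability at most $\big(4^K(3/4)^{G/5}\big)^{|\mathcal V|}\le N^{-|\mathcal V|}$. ∎

### 5.3 Proof of (ii)

Work on $\Omega_0$. Let $x$ be $\xi$-leading and let $w_0\in B(x,L)$. Let $y$ and $w$ be lattice points nearest to $x$ and $w_0$ respectively, and suppose that neither is a defect. We must show that

$$\tau(B(w_0,\Lambda^{24}))\le\tau(x)+(1/v+\Lambda^{-3})L. \tag{5.1}$$

Let $n_1$ be the first $n$ with $nh\ge\tau(x)$. Since $x$ is leading,

$$\tau(x)-\xi(7L+\sqrt d)\le\tau(B(w,6L))\le\tau(x).$$

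So $j=n_1-n_0$ lies in $[0,8\xi L/h]$. Consider the run $(w,j)$, and write $S_n=S_n^w(\rho_n)$.

*Step 1: the run is clean.* Fix $n\in[n_0,n_2)$. We bound the integral of $q_n$ over $B(w,\rho_n+R+2)$.

Let $\omega$ be a Brownian path run backwards from a point of this ball at time $nh$. A Brownian motion leaves the cone $\{|z|\le A-2+v_0s\}$ with probability at most $Ce^{-cA}$. Outside an event of this probability,

$$|\omega(t)-w|\le\rho_n+R+A+v_0(nh-t)\quad\text{for all }t\in[0,nh]. \tag{5.2}$$

The quantity $\rho_n+v_0nh$ is nonincreasing in $n$ and is at most $\rho^*+v_0n_1h$. So (5.2) implies

$$|\omega(t)-w|\le2L+v_0(\tau(x)-t).$$

Suppose that such a path lies in $U_t$ at time $t$. Then $t\ge\tau(\omega(t))\ge\tau(x)-\xi(|\omega(t)-w|+2L)$. As $v_0\xi=\frac12$, the last two inequalities give $|\omega(t)-w|\le6L$. Hence $t\ge\tau(B(w,6L))$.

A path of $H_n$ that satisfies (5.2) therefore belongs to $H_m\setminus H_{m-1}$ for some $m\in[n_0,n]$. By (5.2), it also has $\omega(mh)\in B(w,\varrho_m)$, where $\varrho_m=\lceil\rho_m+R+A\rceil$. From (2.5),

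$$\int_{B(w,\rho_n+R+2)}q_n\le CL^de^{-cA}+\frac1N\sum_{m=n_0}^n\mathfrak m_m(B(w,\varrho_m)).$$

Since $w$ is not overdrawn,

$$\mathfrak m_m(B(w,\varrho_m))\le2\Lambda+2\sum_{l\le m}I_l(B(w,\varrho_m)).$$

The terms with $l<n_0$ vanish. The others are at most $N^{1-\varepsilon}$ by (4.2), because $\rho_l\ge\rho_m$. The integral is therefore at most

$$\Lambda^C\big(e^{-c\sqrt\Lambda}+N^{-\varepsilon}\big)\le\Lambda^{-10d}.$$

Thus every point of $B(w,\rho_n+R+1)$ is clean at time $nh$.

*Step 2: the run ends with $S_{n_2}>0$.* Suppose instead that $S_{n_2}=0$. Let $m$ be the time of the last retreat, or $m=n_0$ if there is none. We claim that

$$\sum_{n=m}^{n_2-1}S_n\ge K. \tag{5.3}$$

There are three cases.

- If there is a retreat, then $S_m=K$, so $m<n_2$ and (5.3) holds.
- If there is none and $|y|>2G$, then $\rho_n\ge\rho^*$ for $n_0\le n\le n_1$, and $B(y,3G)\subset B(w,\rho^*)$. Since $y$ is not thin and $\tau(B(y,G))\le\tau(x)$, we have $\sum_{n=n_0}^{n_1}I_n(B(y,3G))\ge2K$. Each particle counted here has weight at least $\frac12$.
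- If there is none and $|y|\le2G$, then $n_0=0$. For $n\le2K$ we have $\rho_n\ge L+4G$, so $B(0,G)\subset B(w,\rho_n)$. Now (5.3) follows from the definition of $\Omega_0$.

There is no retreat after $m$, and by Step 1 each $X_n$ is given by its exponential formula. The product therefore telescopes:

$$\log\prod_{n=m}^{n_2-1}X_n=\vartheta(S_m-S_{n_2})+\tfrac12\vartheta\gamma h\sum_{n=m}^{n_2-1}S_n\ge\tfrac12\vartheta\gamma hK\ge c\Lambda^2\ge\Lambda .$$

So $w$ is unlucky, which is a contradiction.

*Step 3: conclusion.* Since $S_{n_2}>0$, at time $n_2h$ there is an infectious particle within distance $\Lambda^3+R+2A$ of $w$. Moreover,

$$n_2h\le n_1h+\rho^*/v+h\le\tau(x)+(1/v+\Lambda^{-3})L .$$

This proves (5.1). ∎

## 6. Renormalisation

The next lemma is deterministic. It uses only that $d\ge2$ and that the sets $\{\tau\le t\}$ are compact, connected and contain $0$. Its parameters are arbitrary.

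**Lemma 6.1.** *Suppose that*

$$0<u<u',\qquad 7u'\le\xi'<\xi,\qquad \xi\eta<(u'-u)L,\qquad \ell\ge L .$$

*Let $x$ be $\xi'$-leading, let $w\in\mathbb R^d$, and put $D=|w-x|$. Suppose there is $z$ with $|z|>2\ell$ such that $B(z,\ell)$ contains every $(L,\eta,u,\xi)$-stalled point within distance $\xi(2D+56\ell)/(\xi-\xi')$ of $x$. Then*

$$\tau(B(w,3\ell))\le\tau(x)+u'(D+26\ell).$$

*Proof.* Let $O$ be the open ball of radius $2\ell$ about $z$. Choose $w'\notin O$ with $|w'-w|\le2\ell$. Let $\Delta(y)$ be the distance from $w'$ to $y$ in the path metric in which length inside $O$ counts seven times. Then

$$|y-w'|\le\Delta(y)\le|y-w'|+24\ell .$$

The values of $\Delta$ on $\overline O$ form an interval $J$ of length at most $28\ell$.

Let $g(0)=0$, let $g'=u'$ on $[0,\Delta(x)]\cup J$, and let $g'=\xi$ elsewhere. Our test function is $\psi=g\circ\Delta$. Along a segment its slope is at most $7u'$ inside $O$ and at most $\xi$ outside $O$. So $\psi$ is $\xi$-Lipschitz.

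Let $y$ minimise $\tau+\psi$ over $\mathbb R^d$. A minimiser exists because $\tau$ has compact sublevel sets. Since $\psi$ is $\xi$-Lipschitz, $y$ is $\xi$-leading. We locate $y$ in three steps.

*The point $y$ is not far from $x$.* We have

$$\psi(y)-\psi(x)\ge\xi\big(\Delta(y)-\Delta(x)-28\ell\big)\ge\xi\big(|y-x|-2D-56\ell\big),$$

while $\tau(y)-\tau(x)\ge-\xi'|y-x|$. The sum of the two left sides is at most 0. Hence $|y-x|\le\xi(2D+56\ell)/(\xi-\xi')$.

*The point $y$ is not in $B(z,\ell)$.* Suppose it is. The connected set $\{\tau\le\tau(y)\}$ contains $y$ and $0\notin\overline O$, so it contains a point $y'\in\partial O$. Any two points of $\partial O$ are joined along $\partial O$ by an arc of length at most $2\pi\ell$. Thus

$$\Delta(y')\le\min_{\partial O}\Delta+2\pi\ell<\min_{\partial O}\Delta+7\ell\le\Delta(y).$$

This contradicts the minimality of $y$. By the hypothesis of the lemma, it follows that $y$ is not stalled.

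*The point $y$ is within $L$ of $w'$.* Otherwise every path from $w'$ to $y$ crosses $\partial B(y,L)$, so some $y_1$ on this sphere has $\Delta(y_1)\le\Delta(y)-L$. Since $y$ is leading and not stalled, some $y_2\in B(y_1,\eta)$ has $\tau(y_2)\le\tau(y)+uL$. Then

$$(\tau+\psi)(y_2)\le(\tau+\psi)(y)+uL-u'L+\xi\eta<(\tau+\psi)(y),$$

which is again a contradiction.

Thus $y\in B(w,3\ell)$, and $\tau(y)\le\tau(x)+\psi(x)=\tau(x)+u'\Delta(x)\le\tau(x)+u'(D+26\ell)$. ∎

**Proposition 6.2.** *With probability at least $1-a-o(1)$, as $|w|\to\infty$,*

$$\tau\big(B(w,o(|w|))\big)\le(1/v+5\Lambda^{-3})\,|w|+o(|w|).$$

*Proof.* For $k\ge0$ define

$$Q_k=2^k\Lambda^3,\qquad L_0=L,\qquad L_{k+1}=Q_k^4L_k,\qquad \ell_k=3Q_kL_k,\qquad \eta_k=L_k/Q_k^2,$$

$$\xi_k=8/v+2^{-k},\qquad u_0=1/v+\Lambda^{-3},\qquad u_{k+1}=u_k+2/Q_k .$$

Then $u_k\le1/v+5\Lambda^{-3}$. Say *$k$-stalled* for $(L_k,\eta_k,u_k,\xi_k)$-stalled.

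Lemma 6.1 applies to these parameters with $\ell=\ell_k$, $\xi'=\xi_{k+1}$ and $u'=u_k+1/Q_k$. The distance appearing in its hypothesis is at most $Q_k\max(D,L_{k+1})$. We also have

$$3\ell_k\le\eta_{k+1},\qquad u'(L_{k+1}+26\ell_k)\le u_{k+1}L_{k+1}. \tag{6.1}$$

*Bad points are rare.* Let $\mathcal B_0$ be the set of points within $2L$ of $\mathcal D$. Let $\mathcal B_{k+1}$ be the set of $x$ such that $B(x,Q_kL_{k+1})$ contains two points of $\mathcal B_k$ more than $\ell_k$ apart.

We use the standard count of embedded binary trees, as in [Ra]. A point of $\mathcal B_k$ is the root of a binary tree with $2^k$ leaves in $\mathcal B_0$. The leaves lie within distance $\sum_{i<k}Q_iL_{i+1}\le Q_kL_k$ of the root. By the choice of the $\ell_i$, they are at least $Q_0L_0$ apart. They therefore give $2^k$ defects that are at least $20L$ apart.

Round all vertices of the tree to $\mathbb Z^d$, and note that $\log L_i\le C(i+1)^2\log\Lambda$. For roots in $B(0,L_{k+3})$, the number of possible sets of defects is at most

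$$\exp\Big(C\log\Lambda\sum_{i\le k}2^{k-i}(i+1)^2\Big)\le\Lambda^{C2^k}.$$

Let $\Omega_1$ be the event that $\mathcal B_k\cap B(0,L_{k+3})=\varnothing$ for all $k$. By Proposition 5.1(i),

$$\mathbb P(\Omega_1^c)\le\sum_{k\ge0}\big(\Lambda^CN^{-1/4}\big)^{2^k}=o(1).$$

From now on work on $\Omega_0\cap\Omega_1$. By Lemma 4.2, this event has probability at least $1-a-o(1)$.

*Every $k$-stalled point lies in $\mathcal B_k$.* For $k=0$ this is Proposition 5.1(ii). Assume it for $k$, and let $x\notin\mathcal B_{k+1}$ be $\xi_{k+1}$-leading.

If $B(x,Q_kL_{k+1})$ contains a $k$-stalled point $z$, then $|z|>2\ell_k$ by $\Omega_1$. All other $k$-stalled points of this ball lie in $B(z,\ell_k)$, because $x\notin\mathcal B_{k+1}$. If the ball contains no $k$-stalled point, take any $z$ with $|z|>2\ell_k$. In both cases, Lemma 6.1 and (6.1) show that $x$ is not $(k+1)$-stalled.

*Conclusion.* Let $L_{k+1}\le|w|\le L_{k+2}$. The origin is leading for every slope, and $B(0,Q_kL_{k+2})\subset B(0,L_{k+3})$ contains no $k$-stalled point. Lemma 6.1 with $x=0$ gives

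$$\tau(B(w,3\ell_k))\le(1/v+5\Lambda^{-3})(|w|+26\ell_k).$$

Finally, $\ell_k/|w|\le3Q_k^{-3}$, which tends to 0 as $|w|\to\infty$. ∎

## 7. Proof of the theorems

Choose $\varepsilon$ small in terms of $\delta$.

On the event of Proposition 6.2, the radius of $\mathcal K_t$ grows linearly. Finitely many Brownian particles cannot achieve this, so the epidemic survives there. Hence $\theta\ge1-a-o(1)$ uniformly in $a\le1-\varepsilon$. Together with Proposition 3.1, this proves Theorem 1.

The upper speed in Proposition 3.2 and the lower speed $(1/v+5\Lambda^{-3})^{-1}$ in Proposition 6.2 are, respectively,

$$c_*\Big(1-\frac{(1-\varepsilon)\pi^2}{2(1+2\varepsilon)^2\Lambda^2}+O(\Lambda^{-3})\Big)
\quad\text{and}\quad
c_*\Big(1-\frac{(1+\varepsilon)\pi^2}{2(1-2\varepsilon)^2\Lambda^2}+O(\Lambda^{-3})\Big).$$

Returning to the original units multiplies speeds by $\sqrt\beta$, and $\sqrt\beta\,c_*=\sqrt{2(\beta-\alpha)}$. For small $\varepsilon$, and then small $\lambda$, the first speed is below $v_+$ and the second is above $v_-$. The first of these facts gives Theorem 2(a).

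The second gives the conclusion of Theorem 2(b) on the event of Proposition 6.2. For $a\le1-\delta$, Proposition 3.1 shows that the conditional probability of this event given survival is at least

$$\frac{1-a-o(1)}{1-a+2\varepsilon}\ge1-\delta .$$

This proves Theorem 2(b). ∎
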